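\documentclass[a4paper,twoside,11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Szarek's Inequality for Quadratic Chaos with Best Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Pe{\l}czy\'nski's conjecture that independent random signs $\e_1,\ldots,\e_n$ satisfy
\[
 \E\Big|\sum_{i<j}a_{ij}\e_i\e_j\Big|\ge\frac12\Big(\sum_{i<j}a_{ij}^2\Big)^{1/2}
\]
for all real coefficients $a_{ij}$. The constant $1/2$ is optimal, and equality holds only for multiples of $(\e_i\pm\e_j)(\e_k\pm\e_l)$ with four distinct indices. More generally, $\Var P\le4(\E|P|)^2$ for every polynomial $P$ of degree at most two in these signs. This is the degree-two analogue of Szarek's sharp Khinchin inequality, and it improves the constant $1/e$ of Ivanisvili and Tkocz.
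\end{abstract}

\section{Introduction}
\subsection{Background}
We write $\e=(\e_1,\ldots,\e_n)$ for a uniformly random point of $\{-1,1\}^n$ and $\|X\|_p=(\E|X|^p)^{1/p}$. Answering a question of Littlewood, Szarek \cite{Sza76} showed that
\begin{equation}\label{eq:szarek}
 \E\Big|\sum_{j=1}^n a_j\e_j\Big|\ge\frac1{\sqrt2}\Big(\sum_{j=1}^n a_j^2\Big)^{1/2},
\end{equation}
with equality only for multiples of $\e_i\pm\e_j$, $i\ne j$. Other proofs are due to Haagerup \cite{Haa81}, Tomaszewski \cite{Tom87}, Lata{\l}a and Oleszkiewicz \cite{LO94}, and Tang and Tkocz \cite{TT26}. The stability of \eqref{eq:szarek} was established by De, Diakonikolas and Servedio \cite{DDS16} and made explicit in \cite{ENT24,FW26}. Xie \cite{Xie26} recently found the optimal stability constant.

Much less is known for polynomials of higher degree. By Bonami's hypercontractive inequality \cite{Bon70}, their $L_1$ and $L_2$ norms are comparable up to a factor that depends only on the degree. In particular, $\|P\|_2\le e^d\|P\|_1$ when $P$ has degree at most $d$ \cite[Theorem~9.22]{OD14}; see \cite{EI20,IX26} for later work on this problem. For a homogeneous chaos of degree $d$, Ivanisvili and Tkocz \cite{IT19} lowered the factor to $e^{d/2}$ using complex hypercontractivity. To our knowledge, the best constant was not known for any $d\ge2$.

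The first case beyond \eqref{eq:szarek} is the quadratic chaos
\begin{equation}\label{eq:Q}
 Q=\sum_{1\le i<j\le n}a_{ij}\e_i\e_j.
\end{equation}
Pe{\l}czy\'nski's conjecture, recorded in \cite{IT19}, asserts that $\|Q\|_2\le2\|Q\|_1$. The product $(\e_1+\e_2)(\e_3+\e_4)$ shows that $2$ cannot be lowered. If $Q$ is bilinear in two disjoint sets of variables, the conjecture follows from two applications of \eqref{eq:szarek} and Minkowski's inequality. Reducing a general $Q$ to this case by a random bipartition gives only $2\sqrt2$, and the best bound we are aware of is the constant $e$ from \cite{IT19}. Our main theorem proves the conjecture.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For every $n$ and all real numbers $a_{ij}$,
\begin{equation}\label{eq:main}
 \E\Big|\sum_{i<j}a_{ij}\e_i\e_j\Big|\ge\frac12\Big(\sum_{i<j}a_{ij}^2\Big)^{1/2}.
\end{equation}
Equality holds if and only if the chaos is $c(\e_i\pm\e_j)(\e_k\pm\e_l)$ for some $c\in\R$ and distinct $i,j,k,l$.
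\end{theorem}

Our argument compares an extremal polynomial with those obtained by identifying two of its variables. This operation creates a constant term, so we prove a stronger statement that allows terms of lower order.

\begin{theorem}\label{thm:stronger}
Every real polynomial $P$ of degree at most two in $\e_1,\ldots,\e_n$ satisfies
\begin{equation}\label{eq:stronger}
 \sqrt{\Var P}\le2\E|P|.
\end{equation}
With the convention $\e_0=1$, equality holds if and only if $P=c(\e_i\pm\e_j)(\e_k\pm\e_l)$ for some $c\in\R$ and distinct nonnegative indices $i,j,k,l$.
\end{theorem}

Here is an outline of the proof. Let $h$ minimize $\E|h|$ subject to $\Var h=1$, and let $A$ be its coefficient matrix. The spectral gap argument of Lata{\l}a and Oleszkiewicz \cite{LO94}, which is enough in degree one, now says only that $|h|$ has large Fourier weight on level two. The main new step is an upper bound for that weight. Each level-two coefficient of $|h|$ records the change in $\E|h|$ when two variables are identified, and minimality controls this change in terms of $A$ and $A^2$. Unless $h$ is one of the stated products, the two bounds force $A$ to have a dominant eigenvalue. We rule this out by testing $h$ against a bounded trigonometric polynomial built from the corresponding eigenvector.

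Identifying variables goes back to Szarek's and Tomaszewski's proofs of \eqref{eq:szarek}. Our use of \eqref{eq:szarek} on one of the two resulting polynomials is modelled on the arguments near the extremizer in \cite{ENT24,FW26}. The test functions come from the imaginary Riesz products of Salem and Zygmund \cite{SZ47}.

Standard arguments extend Theorem~\ref{thm:main} to vector coefficients and to other moments.

\begin{corollary}\label{cor:moments}
Let the coefficients in \eqref{eq:Q} belong to a real or complex Hilbert space. If $0<p\le1$ and $p\le q\le2$, then
\[
 \|Q\|_q\le4^{1/p-1/q}\|Q\|_p,
\]
and the constant is optimal.
\end{corollary}

Since $|\E P|\le\E|P|$, Theorem~\ref{thm:stronger} also gives $\|P\|_2\le\sqrt5\,\|P\|_1$ for every $P$ of degree at most two. By the Cauchy--Schwarz argument of Gotsman and Linial \cite{GL94}, every quadratic threshold function therefore has Fourier weight at least $1/5$ on levels $0$, $1$ and $2$. We do not know whether $\sqrt5$ can be replaced by $2$ in this uncentered inequality, and we do not address degrees $d\ge3$.

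\subsection{Organization of Proofs}
Section~\ref{sec:proofs} opens with three lemmas, from which we deduce Theorem~\ref{thm:stronger}, Theorem~\ref{thm:main} and Corollary~\ref{cor:moments}. The lemmas are proved in Sections~\ref{subsec:gap}, \ref{subsec:merge} and \ref{subsec:test}. The only nonelementary input is \eqref{eq:szarek} with its equality cases. All decimals denote exact rational numbers.

\section{Proofs}\label{sec:proofs}
Let $\mathcal H_n$ be the set of polynomials
\[
 h=a_0+\sum_{1\le i<j\le n}a_{ij}\e_i\e_j\qquad\text{with}\qquad\Var h=\sum_{i<j}a_{ij}^2=1.
\]
For $h\in\mathcal H_n$, let $A=(a_{ij})$ be the associated symmetric matrix with zero diagonal, so that $\tr A^2=2$. Put
\[
 I_i=(A^2)_{ii}=\sum_j a_{ij}^2,\qquad
 \beta_{ij}=\frac{\E\big[|h|\,\e_i\e_j\big]}{\E|h|}\quad(i\ne j).
\]
Sums over $i\ne j$ run over ordered pairs. Because $\E|h|\ge|a_0|$, the functional $\E|h|$ attains its minimum on $\mathcal H_n$. We call a polynomial at which it does so a \emph{minimizer}. We call $h$ a \emph{basic product} if $h=\pm\frac12(\e_i\pm\e_j)(\e_k\pm\e_l)$ with distinct $i,j,k,l$. A basic product has $\E|h|=1/2$.

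\begin{lemma}\label{lem:gap}
If $h\in\mathcal H_n$ and $\E|h|\le1/2$, then $I_i\le1/2$ for every $i$, and
\begin{equation}\label{eq:gap}
 \sum_{i\ne j}\beta_{ij}^2\ge4+16a_0^2.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:merge}
Let $h\in\mathcal H_n$ be a minimizer with $\E|h|\le1/2$. If $h$ is not a basic product, then
\begin{equation}\label{eq:merge}
 \sum_{i\ne j}\beta_{ij}^2\le\sum_i\Big(1+\frac43I_i\Big)(A^4)_{ii}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:test}
Let $h\in\mathcal H_n$ and $\E|h|\le1/2$. Suppose that $Au=\lambda u$, where $u$ is a unit vector with $\max_j u_j^2\le0.26$, and put $\kappa=\sum_j u_j^4$. Then
\begin{equation}\label{eq:testone}
 \lambda\le\frac23|a_0|+\frac13e^{3(1-\kappa)/2}.
\end{equation}
If $\kappa\le0.22$, then also
\begin{equation}\label{eq:testtwo}
 \lambda\le|a_0|+1.18-0.4\kappa.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stronger}]
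Let $\e_{n+1}$ be a new independent sign. The polynomial $P(\e_{n+1}\e_1,\ldots,\e_{n+1}\e_n)$ has the same distribution as $P$, has no linear terms, and reduces to $P$ when $\e_{n+1}=1$. We may also add dummy variables and rescale. It therefore suffices to show that, for $n\ge4$, every minimizer in $\mathcal H_n$ is a basic product.

Suppose that a minimizer $h$ is not a basic product. Comparison with a basic product gives $\E|h|\le1/2$, so Lemmas~\ref{lem:gap} and \ref{lem:merge} yield
\begin{equation}\label{eq:key}
 4+16a_0^2\le\sum_i\Big(1+\frac43I_i\Big)(A^4)_{ii}\le\frac53\tr A^4.
\end{equation}
Replacing $h$ by $-h$ if necessary, we may assume that the operator norm $\lambda$ of $A$ is an eigenvalue. Let $u$ be a corresponding unit eigenvector, and set
\[
 R=2-\lambda^2,\qquad\kappa=\sum_j u_j^4.
\]
Thus $R$ is the sum of the squares of the other eigenvalues.

Since $\tr A^4\le2\lambda^2$, inequality \eqref{eq:key} gives $R\le4/5$. Since $\tr A^4\le\lambda^4+R^2=2+2(1-R)^2$, it also gives
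\begin{equation}\label{eq:crude}
 4+16a_0^2\le\frac{10}3\big(1+(1-R)^2\big).
\end{equation}
Hence $(1-R)^2\ge1/5$, and so
\begin{equation}\label{eq:range}
 0\le R<0.56,\qquad\lambda>1.2.
\end{equation}

We next use the zero diagonal of $A$. Apply the Cauchy--Schwarz inequality to the identities $\lambda=\sum_{i\ne j}a_{ij}u_iu_j$ and $\lambda u_i=\sum_{j:\,j\ne i}a_{ij}u_j$. This gives $\lambda^2\le2(1-\kappa)$ and $\lambda^2u_i^2\le I_i(1-u_i^2)$. As $I_i\le1/2$, we obtain
\begin{equation}\label{eq:u}
 \kappa\le\frac R2,\qquad u_i^2\le\frac1{2\lambda^2+1}<0.26.
\end{equation}
In particular, Lemma~\ref{lem:test} applies.

\smallskip
\noindent\emph{Case 1: $\kappa\ge0.22$.} Then $0.44\le R<0.56$, and \eqref{eq:crude} gives $16a_0^2<0.38$. Thus $|a_0|<0.16$, and \eqref{eq:testone} implies
\[
 \lambda\le\frac23\cdot0.16+\frac13e^{1.17}<1.19.
\]
This contradicts \eqref{eq:range}.

\smallskip
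\noindent\emph{Case 2: $\kappa<0.22$.} Write $I_i=\lambda^2u_i^2+r_i$. By the spectral theorem,
\[
 r_i\ge0,\qquad\sum_i r_i=R,\qquad(A^4)_{ii}\le\lambda^4u_i^2+Rr_i.
\]
By \eqref{eq:u}, $\sum_i I_iu_i^2\le\lambda^2\kappa+0.26R$. The first inequality in \eqref{eq:key}, together with $I_i\le1/2$, now gives
\begin{equation}\label{eq:upper}
 4+16a_0^2\le\lambda^4\Big(1+\frac43\big(\lambda^2\kappa+0.26R\big)\Big)+\frac53R^2.
\end{equation}
In the other direction, $(4|a_0|-0.6)^2\ge0$ and \eqref{eq:testtwo} give
\begin{equation}\label{eq:lower}
 4+16a_0^2\ge3.64+4.8|a_0|\ge4.8\lambda+1.92\kappa-2.024.
\end{equation}
The coefficient of $\kappa$ in \eqref{eq:upper} is $\frac43\lambda^6>1.92$. So the inequality between the right-hand sides of \eqref{eq:lower} and \eqref{eq:upper} remains true when $\kappa$ is increased to $R/2$. Substituting $\lambda^2=2-R$ and expanding, we get
\begin{equation}\label{eq:onevariable}
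 4.8\sqrt{2-R}+0.96R-2.024\le4+2.72R-6.72R^2+\Big(\frac{326}{75}R-\frac23R^2\Big)R^2.
\end{equation}
On $[0,0.56]$, the expression in parentheses increases and stays below $2.23$. On the same interval, $\sqrt{2-R}\ge1.414-0.383R$, by concavity and the values at the endpoints. Hence \eqref{eq:onevariable} implies
\[
 4.76-0.88R\le4+2.72R-4.4R^2,
\]
that is, $4.4R^2-3.6R+0.76\le0$. This is impossible, because the discriminant is $12.96-13.376<0$.

Both cases are contradictory, so every minimizer is a basic product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:stronger} to $Q$, whose variance is $\sum_{i<j}a_{ij}^2$. A nonzero equality case that involves the index $0$ has linear terms, so it is not of the form \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
We may regard the coefficients as vectors in some $\R^N$. Let $G$ be a standard Gaussian vector in $\R^N$, independent of $\e$. By Theorem~\ref{thm:main} and Jensen's inequality,
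\[
 \sqrt{\frac2\pi}\,\|Q\|_1=\E|\langle Q,G\rangle|
 \ge\frac12\E\Big(\sum_{i<j}\langle a_{ij},G\rangle^2\Big)^{1/2}
 \ge\frac12\Big(\sum_{i<j}\big(\E|\langle a_{ij},G\rangle|\big)^2\Big)^{1/2}
 =\frac12\sqrt{\frac2\pi}\,\|Q\|_2.
\]
For $Q\ne0$, H\"older's inequality shows that $s\mapsto\log\|Q\|_{1/s}$ is convex. We have just seen that its chord over $[1/2,1]$ has slope at least $-\log4$. Since $1/q\ge1/2$ and $1/p\ge1$, the same is true of its chord over $[1/q,1/p]$ when $p<q$. This is the asserted inequality. Equality holds for a basic product, whose absolute value is $2$ with probability $1/4$ and zero otherwise.
\end{proof}

\subsection{The spectral gap estimate}\label{subsec:gap}
We prove Lemma~\ref{lem:gap}, following the method of \cite{LO94}. Put $g=\E|h|$. For a function $F$ on the cube, let $\partial_iF$ be half the difference between its values at $\e_i=1$ and at $\e_i=-1$. Then $\partial_ih=\sum_j a_{ij}\e_j$. The triangle inequality and \eqref{eq:szarek} give
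\[
 \frac12\ge g\ge\E|\partial_ih|\ge\sqrt{I_i/2},
\]
so $I_i\le1/2$.

Now expand $F=|h|$ as $\sum_T\widehat F(T)\prod_{j\in T}\e_j$ and write $W_k=\sum_{|T|=k}\widehat F(T)^2$. As $F(-\e)=F(\e)$, we have $W_k=0$ for odd $k$. Moreover,
\[
 W_0=g^2,\qquad2W_2=g^2\sum_{i\ne j}\beta_{ij}^2,\qquad\sum_kW_k=\E h^2=1+a_0^2.
\]
Since $|\partial_iF|\le|\partial_ih|$ pointwise,
\[
 2=\sum_i\E(\partial_ih)^2\ge\sum_i\E(\partial_iF)^2=\sum_kkW_k\ge2W_2+4\big(1+a_0^2-g^2-W_2\big).
\]
Therefore $2W_2\ge2+4a_0^2-4g^2$. Dividing by $g^2\le1/4$ proves \eqref{eq:gap}.\hfill$\square$

\subsection{Identifying two variables}\label{subsec:merge}
The proof of Lemma~\ref{lem:merge} uses the following elementary inequality.

\begin{lemma}\label{lem:scalar}
Let $\gamma,s\ge0$ and $0\le d\le5/9$ satisfy
\[
 2\gamma+s=2d-d^2,\qquad4s\ge(1-d)(5d-1).
\]
Then, with $p=\gamma+s$,
\[
 d^2\le\Big(1+\frac43p\Big)(\gamma^2+sp).
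\]
\end{lemma}

\begin{proof}
Assume that $d>0$, and put $\zeta=d-d^2/2$. Then $\gamma=\zeta-s/2$ and $p=\zeta+s/2$, so $\gamma^2+sp=\zeta^2+\frac34s^2$. We must show that $XY\ge1$, where
\[
 X=1+\frac43d-\frac23d^2+\frac23s,\qquad Y=\Big(1-\frac d2\Big)^2+\frac34\Big(\frac sd\Big)^2.
\]
The two lower bounds on $s$ give
\[
 X\ge X_1:=1+\frac43d-\frac23d^2,\qquad X\ge X_2:=\frac56+\frac73d-\frac32d^2.
\]
Clearly $Y\ge(1-d/2)^2$. For $1/3\le d\le5/9$, we also have $s/d\ge(6-5d-1/d)/4\ge1/3$, by concavity and the values at the endpoints. In this range, therefore,
\[
 Y\ge\Big(1-\frac d2\Big)^2+\frac1{12}\ge1-\frac{18}{25}d,
\]
where the last step holds because $d^2/4-7d/25+1/12$ has negative discriminant. We obtain the following lower bounds for $XY$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
 \text{range of }d&\text{lower bound}&\text{values at the endpoints}\\\hline
 {[0,1/5]}&X_1\cdot(1-d/2)^2&1,\quad2511/2500\\
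 {[1/5,1/3]}&X_2\cdot(1-d/2)^2&2511/2500,\quad325/324\\
 {[1/3,5/9]}&X_2\cdot(1-18d/25)&247/225,\quad1
\end{array}
\]
Each bound is a product of positive concave functions of $d$ on its range. It is thus log-concave and attains its minimum at an endpoint. Hence $XY\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Put $g=\E|h|$. Fix $i\ne j$, and write
\[
 h=a\,\e_i\e_j+\e_i\ell+\e_j\ell'+q,
\]
where $a=a_{ij}$, the linear forms $\ell,\ell'$ do not involve $\e_i$ or $\e_j$, and neither does $q$, which contains the constant term. Let $\gamma=\E[\ell\ell']=(A^2)_{ij}$. We shall prove that
\begin{equation}\label{eq:entry}
 \beta_{ij}^2\le\frac12\sum_{k\in\{i,j\}}\Big(1+\frac43I_k\Big)\big(\gamma^2+a^2I_k\big).
\end{equation}
Neither this claim nor our hypotheses change when $\e_j$ is replaced by $-\e_j$, so we may assume that $\gamma\ge0$.

Substituting $\e_j=\pm\e_i$ in $h$ produces the polynomials
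\[
 h^\pm=\e_i(\ell\pm\ell')+q\pm a,
\]
which satisfy
\[
 \E|h^\pm|=\E\big[|h|(1\pm\e_i\e_j)\big]=g(1\pm\beta_{ij}),\qquad\Var h^\pm=1-a^2\pm2\gamma.
\]
They again consist of a constant and a quadratic chaos, so the minimality of $h$ gives $\E|h^\pm|\ge g\sqrt{\Var h^\pm}$. Set $\nu=\sqrt{1-a^2-2\gamma}$. Both variances are at least $\nu^2$, whence
\begin{equation}\label{eq:beta}
 |\beta_{ij}|\le1-\nu.
\end{equation}

We now derive two constraints on $\nu$ from \eqref{eq:szarek}. Averaging over $\e_i$ gives
\[
 \E|h^\pm|=\E\max\{|\ell\pm\ell'|,|q\pm a|\}.
\]
Note also that $\E(\ell+\ell')^2\ge4\gamma$. The first constraint comes from
\[
 2g=\E|h^+|+\E|h^-|\ge\E|\ell+\ell'|+g\nu\ge\sqrt{2\gamma}+g\nu.
\]
As $g\le1/2$, this implies $8\gamma\le(2-\nu)^2$, or equivalently $\nu(4-5\nu)\le4a^2$. For the second, use $|q+a|+|q-a|\ge2|a|$ to get
\begin{align*}
 1\ge2g&\ge\E\big[\max\{|\ell+\ell'|,|q+a|\}+|q-a|\big]\\
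 &\ge\E\max\{|\ell+\ell'|,2|a|\}
 =\E|\ell+\ell'+2a\e_i|\ge\sqrt{2\gamma+2a^2}.
\end{align*}
This says that $a^2\le\nu^2$. Together,
\begin{equation}\label{eq:pair}
 \nu(4-5\nu)\le4a^2\le4\nu^2,
\end{equation}
so either $\nu=0$ or $\nu\ge4/9$.

Suppose that $\nu=0$. Then $a=0$ by \eqref{eq:pair}. Since $\nu^2=\E(\ell-\ell')^2+\Var q$, we also have $\ell=\ell'$ and $q=a_0$. Thus $h=a_0+(\e_i+\e_j)\ell$ with $\E\ell^2=1/2$, and
\[
 \frac12\ge g=\frac12|a_0|+\frac12\E|a_0+2\ell|\ge\frac12|a_0|+\E|\ell|\ge\frac12|a_0|+\frac12.
\]
It follows that $a_0=0$ and that $\ell$ is an equality case of \eqref{eq:szarek}. Then $h$ is a basic product, contrary to our assumption.

Consequently $d=1-\nu$ lies in $[0,5/9]$. By the definition of $\nu$ and \eqref{eq:pair}, Lemma~\ref{lem:scalar} applies with $s=a^2$. Combining it with \eqref{eq:beta}, we find that
\[
 \beta_{ij}^2\le\Big(1+\frac43p\Big)(\gamma^2+a^2p),\qquad p=\gamma+a^2.
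\]
The right-hand side is nondecreasing and convex as a function of $p\ge0$. Moreover, $2\gamma\le\E\ell^2+\E\ell'^2=I_i+I_j-2a^2$, so $p\le(I_i+I_j)/2$. This proves \eqref{eq:entry}.

Finally, sum \eqref{eq:entry} over all ordered pairs. Using $\sum_j a_{ij}^2=I_i=(A^2)_{ii}$, we obtain
\[
 \sum_{i\ne j}\beta_{ij}^2\le\sum_i\Big(1+\frac43I_i\Big)\Big(\sum_{j:\,j\ne i}(A^2)_{ij}^2+I_i^2\Big)
 =\sum_i\Big(1+\frac43I_i\Big)(A^4)_{ii}.\qedhere
\]
\end{proof}

\subsection{The estimate for the dominant eigenvalue}\label{subsec:test}
It remains to prove Lemma~\ref{lem:test}. For $t>0$, define
\[
 \theta_j=\arctan(\sqrt t\,u_j),\qquad\Theta=\sum_j\theta_j\e_j,\qquad\Pi_t=\prod_j(1+tu_j^2)^{1/2}.
\]
Writing $\mathrm i$ for the imaginary unit, we have $e^{\mathrm i\Theta}=\Pi_t^{-1}\prod_j(1+\mathrm i\sqrt t\,u_j\e_j)$. Since $\sum_{i<j}a_{ij}u_iu_j=\lambda/2$, it follows that
\begin{equation}\label{eq:firstharmonic}
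 \E[h\cos\Theta]=\Pi_t^{-1}\Big(a_0-\frac{t\lambda}2\Big).
\end{equation}
The function
\[
 \frac{y-\log(1+y)}{y^2}=\int_0^1\frac{s}{1+sy}\,ds
\]
decreases for $y>0$. It exceeds $0.37$ at $y=0.52$ and exceeds $1/3$ at $y=0.78$. Applying this with $y=2u_j^2$ and with $y=3u_j^2$ gives
\begin{equation}\label{eq:Pi}
 \Pi_2\le e^{1-0.74\kappa},\qquad\Pi_3\le e^{3(1-\kappa)/2}.
\end{equation}
Now \eqref{eq:testone} follows from \eqref{eq:firstharmonic} with $t=3$, because $|\E[h\cos\Theta]|\le\E|h|\le1/2$.

For \eqref{eq:testtwo}, we take $t=2$ and add a third harmonic to the test function. The maximum of $|\frac32c-\frac23c^3|$ on $[-1,1]$ is $\sqrt3/2$, so
\[
 \Big|\cos\Theta-\frac16\cos3\Theta\Big|=\Big|\frac32\cos\Theta-\frac23\cos^3\Theta\Big|\le\frac{\sqrt3}2.
\]
By \eqref{eq:firstharmonic} and $\E|h|\le1/2$,
\begin{equation}\label{eq:twoterms}
 \lambda-|a_0|\le\frac{\sqrt3}4\Pi_2+\frac16\Pi_2\big|\E[h\cos3\Theta]\big|.
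\end{equation}

To estimate the last term, put $y_j=2u_j^2$. Then $0\le y_j\le0.52$, $\sum_j y_j=2$ and $\sum_j y_j^2=4\kappa$. Cubing $1+\mathrm i\sqrt2\,u_j$ shows that
\[
 \cos^23\theta_j=\frac{(1-3y_j)^2}{(1+y_j)^3},\qquad\sin^23\theta_j=\frac{y_j(3-y_j)^2}{(1+y_j)^3}.
\]
Let $c_T$ be the Fourier coefficients of $e^{3\mathrm i\Theta}=\prod_j(\cos3\theta_j+\mathrm i\e_j\sin3\theta_j)$. Then
\begin{align*}
 \sum_{|T|\le2}|c_T|^2
 &\le36\sum_T6^{-|T|}|c_T|^2
 =36\prod_j\Big(\cos^23\theta_j+\frac16\sin^23\theta_j\Big)\\
 &=36\,\Pi_2^{-6}\prod_j\Big(1-\frac92y_j+8y_j^2+\frac16y_j^3\Big)
 \le36\,\Pi_2^{-6}\,e^{-9+32.4\kappa}.
\end{align*}
In the last step, each factor is nonnegative and at most $\exp(-4.5y_j+8.1y_j^2)$.

Since $|a_0|\le\E|h|\le1/2$, we have $\|h\|_2\le\sqrt5/2$. The concavity of $\log(1+y)$ on $[0,0.52]$ gives $\Pi_2^2\ge1.52^{2/0.52}>5$. As $h$ has degree two, the Cauchy--Schwarz inequality now yields
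\[
 \frac16\Pi_2\big|\E[h\cos3\Theta]\big|\le\|h\|_2\,\Pi_2^{-2}\,e^{-4.5+16.2\kappa}\le0.224\,e^{-4.5+16.2\kappa}.
\]
Inserting this bound and \eqref{eq:Pi} into \eqref{eq:twoterms}, we arrive at
\[
 \lambda-|a_0|\le\frac{\sqrt3}4e^{1-0.74\kappa}+0.224\,e^{-4.5+16.2\kappa}.
\]
The right-hand side is convex in $\kappa$. It is less than $1.1796$ at $\kappa=0$ and less than $1.089$ at $\kappa=0.22$, while $1.18-0.4\kappa$ takes the values $1.18$ and $1.092$ at these points. This proves \eqref{eq:testtwo}, and with it Lemma~\ref{lem:test}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{Bon70}
A.~Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier (Grenoble) \textbf{20} (1970), 335--402.

\bibitem{DDS16}
A.~De, I.~Diakonikolas and R.~A.~Servedio, \emph{A robust Khintchine inequality, and algorithms for computing optimal constants in Fourier analysis and high-dimensional geometry}, SIAM J. Discrete Math. \textbf{30} (2016), 1058--1094.

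\bibitem{EI20}
A.~Eskenazis and P.~Ivanisvili, \emph{Polynomial inequalities on the Hamming cube}, Probab. Theory Related Fields \textbf{178} (2020), 235--287.

\bibitem{ENT24}
A.~Eskenazis, P.~Nayar and T.~Tkocz, \emph{Resilience of cube slicing in $\ell_p$}, Duke Math. J. \textbf{173} (2024); arXiv:2211.01986.

\bibitem{FW26}
X.~Fang and T.~Wang, \emph{A two-regime Khintchine inequality and an improved bound on the degree-1 Fourier weight for linear threshold functions}, arXiv:2608.27908 (2026).

\bibitem{GL94}
C.~Gotsman and N.~Linial, \emph{Spectral properties of threshold functions}, Combinatorica \textbf{14} (1994), 35--50.

\bibitem{Haa81}
U.~Haagerup, \emph{The best constants in the Khintchine inequality}, Studia Math. \textbf{70} (1981), 231--283.

\bibitem{IT19}
P.~Ivanisvili and T.~Tkocz, \emph{Comparison of moments of Rademacher chaoses}, Ark. Mat. \textbf{57} (2019), 121--128.

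\bibitem{IX26}
P.~Ivanisvili and X.~Xie, \emph{Grokability in five inequalities}, arXiv:2605.05193 (2026).

\bibitem{LO94}
R.~Lata{\l}a and K.~Oleszkiewicz, \emph{On the best constant in the Khinchin--Kahane inequality}, Studia Math. \textbf{109} (1994), 101--104.

\bibitem{OD14}
R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{SZ47}
R.~Salem and A.~Zygmund, \emph{On lacunary trigonometric series}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 333--338.

\bibitem{Sza76}
S.~J.~Szarek, \emph{On the best constants in the Khinchin inequality}, Studia Math. \textbf{58} (1976), 197--208.

\bibitem{TT26}
C.~Tang and T.~Tkocz, \emph{Szarek and Ball made simple}, arXiv:2610.28384 (2026).

\bibitem{Tom87}
B.~Tomaszewski, \emph{A simple and elementary proof of the Khintchine inequality with the best constant}, Bull. Sci. Math. (2) \textbf{111} (1987), 103--109.

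\bibitem{Xie26}
X.~Xie, \emph{Stability of Szarek's inequality with best constant}, arXiv:2610.07526 (2026).

\end{thebibliography}

\end{document}
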